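\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\pr}{\partial}
\newcommand{\G}{\mathfrak{g}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nm}[1]{\lVert#1\rVert}

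\begin{document}

\begin{center}
{\Large\bf The Einstein vacuum equations below $L^2$ curvature:\\[1mm] control of the evolution in $H^s$ for $s>26/15$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.4cm}

{\bf Abstract.} The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel controls the time of existence of a vacuum space-time by the $H^2$ size of its initial metric. Its authors expected this exponent to be optimal, because the eikonal equation cannot be controlled below it. We prove that, for small maximal data on $\R^3$, the $H^s$ norm controls the time of existence for every $s>26/15$. This closes more than half of the gap between $H^2$ and the scaling exponent $3/2$. The proof uses no optical function and no parametrix. It removes the quadratic interactions by a renormalization based on the helicity of gravitational waves, and it establishes a Strichartz estimate with a loss of $1/6$ of a derivative on a background which has no Lipschitz bound.

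\section{Introduction}

A Lorentzian $4$-manifold $(\mathcal M,{\bf g})$ is a vacuum space-time if
\begin{equation}\label{EVE}
{\bf Ric}({\bf g})=0.
\end{equation}
Its Cauchy data on a space-like hypersurface $\Sigma_0$ are the induced metric $g$ and the second fundamental form $k$. When $\Sigma_0$ is maximal, they obey
\begin{equation}\label{const}
\mathrm{tr}_gk=0,\qquad \nabla^jk_{ij}=0,\qquad R(g)=|k|^2 .
\end{equation}
One would like to know the smallest $s$ for which the $H^s\times H^{s-1}$ size of $(g,k)$ controls the time of existence. Scaling requires $s\geq 3/2$. The best result we know of is the following theorem, conjectured in \cite{Kl}, which corresponds to $s=2$.

\begin{theorem}[Klainerman, Rodnianski and Szeftel \cite{KRS}]\label{th:KRS}
Consider an asymptotically flat vacuum space-time with a maximal foliation $\Sigma_t$. If the curvature of $g$, $k$ and $\nabla k$ are small in $L^2(\Sigma_0)$, and the volume radius of $\Sigma_0$ on scales $\leq1$ is at least $1/2$, then comparable bounds hold on $\Sigma_t$ for $0\leq t\leq 1$.
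\end{theorem}

The proof relies on the plane wave parametrix constructed by Szeftel in \cite{Sz123}, \cite{Sz4}. Its phase solves the eikonal equation, and $L^2$ curvature is just enough to keep the level sets of the phase regular. For this reason, it was conjectured in \cite[Section 1.2]{KRS} that $s=2$ cannot be lowered. We show that the time of existence is controlled well below this exponent.

\begin{theorem}\label{th:main}
Let $26/15<s<2$. There is $\ep_0>0$ with the following property. Let $(\R^3,g,k)$ solve \eqref{const}, in harmonic coordinates, with $g-\delta\in L^6$ and $\pr g,k\in H^m$ for all $m$. Assume that
$$\nm{\pr g}_{H^{s-1}}+\nm{k}_{H^{s-1}}\leq\ep_0 .$$
Then these data have a smooth vacuum development $[0,1]\times\R^3$, foliated by maximal hypersurfaces with lapse close to $1$. In harmonic coordinates on the leaves,
$$\sup_{0\leq t\leq1}\nm{(\pr g,k)(t)}_{H^r}\les\nm{(\pr g,k)(0)}_{H^r},\qquad s-1\leq r\leq 2 .$$
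\end{theorem}

The constant $\ep_0$ depends only on $s$. In particular, the $L^2$ norm of the curvature may be arbitrarily large.

\begin{remark}
For general quasilinear wave equations in $3+1$ dimensions, the classical condition $s>5/2$ was first improved with Strichartz estimates, see \cite{BC}, \cite{Ta}. The range $s>2$ was reached in \cite{KR} for \eqref{EVE} and in \cite{ST} in general; see \cite{Wa} for an elliptic gauge. That range is optimal for general equations \cite{Li}, and for \eqref{EVE} in wave coordinates \cite{EL}. The closest precedent for our result is the work of Ai, Ifrim and Tataru \cite{AIT} on time-like minimal surfaces, which gains $1/4$ of a derivative over \cite{ST} in three space dimensions. Theorem \ref{th:main} gains $4/15$.
\end{remark}

\begin{remark}
Like Theorem \ref{th:KRS}, Theorem \ref{th:main} bounds smooth solutions in terms of rough norms. We do not prove uniqueness or continuous dependence for rough solutions, we do not treat large data, and the range $3/2<s\leq26/15$ remains open.
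\end{remark}

\begin{remark}
Harmonicity of the initial coordinates is not a restriction. For data which are small in arbitrary coordinates, a Neumann series solves $\Delta_g(x^i+\phi^i)=0$ with $\pr\phi\in L^6$ and $\pr^2\phi$ small in $H^{s-1}$. The bi-Lipschitz map $x+\phi$ preserves the assumptions up to a constant.
\end{remark}

The proof has three ingredients.
{\em\begin{enumerate}
\item[{\bf A}] Reduce \eqref{EVE}, at each frequency, to a half-wave equation whose quadratic terms vanish to second order at the resonances.
\item[{\bf B}] Conjugate these terms away, up to errors controlled by the square of a norm of the metric at the level of $C^{17/30}$.
\item[{\bf C}] Prove a Strichartz estimate which bounds this norm in $L^2_t$.
\end{enumerate}}

The cancellation in {\bf A} is the helicity selection rule familiar from the three-graviton vertex. Step {\bf B} is a normal form in the sense of Shatah \cite{Sh}. We take from \cite{AIT} the aim of producing balanced errors, and from Tao \cite{Tao} the idea of renormalizing by a product over dyadic scales. Here the factors have large phases and their symbols are singular in the angle. We order them by transverse frequency, and we measure observables only through their first commutators with $x$ and $D$. Such seminorms are used in quantum optimal transport, see for instance \cite{CH}. In {\bf C} we use the short time intervals of \cite{BC}, \cite{Ta}, a count of tubes as in \cite{ST}, and a Morrey norm which plays the role of the improved Strichartz estimates of \cite{KT}. The loss of $1/6$ is the one found in \cite{Ta} for Lipschitz metrics. We obtain it for a rougher metric because {\bf B} provides almost conserved directions of propagation.

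\section{Main results}

\subsection{Maximal foliation and harmonic coordinates}

We write ${\bf g}=-n^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)$ and impose $\mathrm{tr}_gk=0$ and $g^{ab}\Gamma^i_{ab}=0$. Let $\pr$ be the spatial gradient, $D=-i\pr$, and
$$\G=(g,n,X),\qquad \G_0=(\delta,1,0),\qquad w=(\pr\G,k).$$
In this gauge (see \cite{AM}) the equations are \eqref{const} and
\begin{align}
(\pr_t-X\cdot\pr)g_{ij}&=-2nk_{ij}+g_{lj}\pr_iX^l+g_{il}\pr_jX^l,\label{eqg}\\
(\pr_t-X\cdot\pr)k_{ij}&=-\tfrac12ng^{ab}\pr_a\pr_bg_{ij}-\pr_i\pr_jn+nQ_{ij}+\Gamma^l_{ij}\pr_ln+k_{lj}\pr_iX^l+k_{il}\pr_jX^l,\label{eqk}\\
g^{ab}\pr_a\pr_bn&=n|k|^2,\qquad g^{ab}\pr_a\pr_bX^i=2k^{ai}\pr_an-2nk^{ab}\Gamma^i_{ab}.\label{ell}
\end{align}
Here $Q$ is a linear combination of $g$-contractions of $\pr g\otimes\pr g$ and of $k\otimes k$. By \eqref{const} and the gauge conditions, each of the expressions
\begin{equation}\label{cons2}
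g^{ab}\pr_ak_{bj},\qquad g^{ab}\pr_ck_{ab},\qquad g^{ab}\pr_c(\pr_ag_{bj}-\tfrac12\pr_jg_{ab}),\qquad g^{ab}g^{ij}\pr_a\pr_bg_{ij}
\end{equation}
has the form $f(g)ww$ with $f$ smooth.

A solution on $[0,T]\times\R^3$ is \emph{regular} if $\G-\G_0\in L^6$ and $w\in C^1([0,T];H^m)$ for all $m$. Set $\sigma=s-1\in(11/15,1)$. If $(\pr g,k)$ is small in $H^\sigma$, the operators in \eqref{ell} are small perturbations of $\Delta:\dot H^1\cap\dot H^{1+\sigma}\to\dot H^{-1}\cap H^{\sigma-1}$. Since $H^\sigma\cdot H^\sigma\subset L^{6/5}\cap H^{\sigma-1}$, they determine $n$ and $X$, and
\begin{equation}\label{ell2}
\nm{\G-\G_0}_\infty+\nm{w}_{H^\sigma}\les\nm{(\pr g,k)}_{H^\sigma}.
\end{equation}

\subsection{Notation}\label{sec:not}

Frequencies $\la,\mu,\ka\geq1$ are dyadic. We denote by $P_{\leq\la}$ the usual smooth cutoff, and set $P_\la=P_{\leq\la}-P_{\leq\la/2}$ for $\la\geq 2$, $P_1=P_{\leq1}$, and $f_\la=P_\la f$. An unlabelled norm is an operator norm on $L^2$, and $\re F=(F+F^*)/2$. We use the Morrey norm
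$$\nm{f}_M=\sup_{x\in\R^3,\,R>0}R^{-1}\nm{f}_{L^2(|y-x|<R)} .$$
Cauchy--Schwarz applied to the kernel of $P_{\leq\la}$ gives
\begin{equation}\label{mor}
\begin{gathered}
\nm{P_{\leq\la}f}_\infty\les\la^{1/2}\nm f_M,\qquad \nm{P_{\leq\la}(ff')}_\infty\les\la\nm f_M\nm{f'}_M,\\
\nm{P_{\leq\la}(ff')}_2\les\la^{1/2}\nm f_M\nm{f'}_2 .
\end{gathered}
\end{equation}
Bernstein's inequality in two variables gives
\begin{equation}\label{cyl}
\nm f_M\les\rho\nm f_2\quad\text{if the spectrum of $f$ lies in a cylinder of radius $\rho$.}
\end{equation}

Symbols are quantized on the left. They depend smoothly on $\G$ near $\G_0$, so that a Fourier series writes them as rapidly convergent sums of products $a(\G)q(\xi)$. We argue on one such product without further comment. A function is \emph{adapted} to a box if it is supported in a comparable box and has bounded derivatives once the box is rescaled to unit size. Suppose that $a$ has spectrum in $|\eta|\les\ka$ and that $m$ is adapted to a box with all sides at least $d\gtrsim\ka$. Expanding $\int_0^1\nabla m(\xi+\tau\eta)d\tau$ in a Fourier series in $\eta$, we find
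\begin{equation}\label{comm}
[m(D),a]=d^{-1}\sum_l(\pr a)(\cdot+y_l)\,m_l(D)=d^{-1}\sum_l\widetilde m_l(D)\,(\pr a)(\cdot+y_l).
\end{equation}
The $m_l,\widetilde m_l$ are adapted to the same box with rapidly decaying bounds, and the $y_l$ do not depend on $m$.

\subsection{The a priori estimate}

We fix
$$\al=\tfrac{17}{30},\qquad\gamma=\al-\tfrac12=\tfrac1{15},\qquad\beta=\tfrac29,\qquad 0<\delta<\min\big(10^{-3},\tfrac13(\sigma-\tfrac{11}{15})\big),$$
and define
$$E_r(t)=\nm{w(t)}_{H^r},\qquad B(t)=1+\sup_\la\la^\gamma\nm{w_\la(t)}_M .$$

\begin{theorem}\label{th:ap}
There is $\ep_0>0$ such that every regular solution on $[0,T]$, $T\leq1$, with $\nm{(\pr g,k)(0)}_{H^\sigma}\leq\ep_0$ satisfies
$$\int_0^TB^2dt\leq2,\qquad\sup_{[0,T]}E_r\les\nm{(\pr g,k)(0)}_{H^r}\quad(\sigma\leq r\leq2).$$
\end{theorem}

Theorem \ref{th:main} follows from this and the classical local theory: the data launch a regular solution, which continues as long as $\nm{w}_{H^2}$ stays bounded and $\nm w_{H^\sigma}$ stays small. This is proved in \cite{AM} on closed manifolds. The iteration and the propagation of the gauge and the constraints rest there on energy estimates and on the invertibility of the lapse and shift operators. They apply on $\R^3$ with the invertibility noted before \eqref{ell2}.

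\section{Proof of Theorem \ref{th:ap} (control of the evolution)}

\subsection{The bootstrap assumptions}

By continuity in $T$, we may assume that
\begin{equation}\label{boot}
\sup_{[0,T]}E_\sigma\leq\ep,\qquad\int_0^TB^2dt\leq4,
\end{equation}
where $\ep$ is small and is a large multiple of $\ep_0$. Implicit constants do not depend on $\ep$, which is chosen after all other parameters. For $r\in[\sigma,2]$, introduce the frequency envelope
$$c_\la(t)=\la^{-r}\sup_{\la'}\min(\la/\la',\la'/\la)^\delta\,\la'^{\,r}\nm{w_{\la'}(t)}_2 .$$
Then $\sum\la^{2r}c_\la^2\sim E_r^2$, and $c_\la\leq(\mu/\la)^{11/15}c_\mu$ for $\la\geq\mu$. We write $q=\OO_\la$ if
$$\nm q_2\les\min(\la^{-\al}B,\ep)\,c_\la\qquad\text{and}\qquad\nm q_\infty\les\la^{1-2\al}B^2 .$$

\begin{lemma}\label{lem:prod}
Let $f=f(\G)$ be a smooth function of $\G$.
\begin{enumerate}
\item[(a)] We have $\nm{P_\la(fw)}_2\les c_\la$, $\nm{P_\la(fw)}_M\les\la^{-\gamma}B$, and
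$$\nm{f-P_{\leq\la}f}_\infty+\la^{-1}\nm{\pr P_{\leq\la}f}_\infty\les\min(\la^{-\al}B,\ep\la^{-7/30}).$$
If $f$ depends only on $g$, then $\pr$ may be replaced by $\pr_t$.
\item[(b)] We have $P_\la(fw)=fw_\la+\OO_\la$ and $P_\la(fww)=\la\OO_\la$.
\item[(c)] For $\la\geq2$, $\pr(n,X)_\la=\OO_\la$ and $P_\la f=\pr_gf\cdot g_\la+\la^{-1}\OO_\la$. Moreover $\nm{\pr(n,X)}_\infty\les B^2$ and $E_r\les\nm{(\pr g,k)}_{H^r}$.
\end{enumerate}
\end{lemma}

Let $\Pi(g,\xi)$ be the $g$-orthogonal projection onto the symmetric tensors $h$ with $\mathrm{tr}_gh=0$ and $g^{ab}\xi_ah_{bj}=0$. Set $\ell=|\xi|_g$, $p^\pm=\pm n\ell+X\cdot\xi$, $p=p^+$, and
$$W^\pm_\la=k_\la\mp\tfrac i2(P_{\leq\la/100}\ell)(x,D)g_\la,\qquad\la\geq2 .$$

\begin{lemma}\label{lem:W}
We have $(\pr_t-ip^\pm(\G,D))W_\la^\pm=\la\OO_\la$, and
$$k_\la=\tfrac12\sum_\pm\Pi(g,D)W^\pm_\la+\OO_\la,\qquad g_\la=\sum_\pm\pm i(\ell^{-1}\Pi)(g,D)W^\pm_\la+\la^{-1}\OO_\la .$$
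The second formula holds for $\pr g_\la$ with the symbol multiplied by $i\xi$ and error $\OO_\la$.
\end{lemma}

Both lemmas are proved in Appendix \ref{app:A}.

\subsection{The basic computation}

The following heuristic explains the exponents. A metric wave of frequency $\la$ has amplitude $\la^{-\al}B$. Because it is transverse and traceless, it changes the energy of a higher frequency wave travelling at an angle $\theta$ to it at the rate $\theta^2\la^{1-\al}B$. This is harmless for $\theta\les\la^{-\beta}$. For larger angles the interaction oscillates with frequency $\la\theta^2$, and we can integrate by parts in time. Resolving the angle $\theta$ requires a region of width $(\la\theta)^{-1}$, on which the metric varies by $(\la\theta)^{-\al}B$. The resulting error is $\la^{1-\al}(\la\theta)^{-\al}B^2$. Let $\theta_\la$ be the least dyadic number $\geq\la^{-\beta}$. Since $1-\al-2\beta=-\frac1{90}$ and $1-2\al+\al\beta=-\frac1{135}$, we have
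\begin{equation}\label{num}
\la^{1-\al}\theta_\la^2+\la^{1-\al}(\la\theta)^{-\al}\les\la^{-1/135}\qquad\text{for }\theta\geq\theta_\la ,
\end{equation}
so both contributions are summable. Finally, a Strichartz estimate with loss $1/6$ bounds $B$ in $L^2_t$ if $s>1+\al+\frac16=\frac{26}{15}$.

\subsection{Structure of the proof of Theorem \ref{th:ap}}

Fix a large frequency $\mu$, and let $\mu_*=c_0\mu$ with $c_0$ a small dyadic constant. Let $\An_j=\{2^{-j}\mu\leq|\xi|\leq2^j\mu\}$. For $j\leq12$, let $\chi_j$ be a smooth radial cutoff equal to $1$ on $\An_j$ and supported in $\An_{j+1/2}$. We also write $\chi_j$ for $\chi_j(D)$.

\subsubsection{Step 1: reduction to a half-wave equation}

For a bilinear symbol $v(\G,\eta,\xi)$ we set
$$\Op_\ka(v)[f]u=(2\pi)^{-6}\iint e^{ix\cdot(\eta+\xi)}\big(P_{\leq\ka}v(\G,\eta,\xi)\big)(x)\big(\widehat f(\eta),\widehat u(\xi)\big)\,d\eta\, d\xi .$$
Let $2\leq\la\leq\mu_*$. A symbol on $|\eta|\sim\la$, $|\xi|\sim\mu$ is \emph{null of sign $\pm$} if it is $n$ times a uniformly smooth function of $(g,\eta/\la,\xi/\mu)$ which vanishes to second order where $\pm\eta$ is a positive multiple of $\xi$. Define the scalar symbol
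$$v^{0,\pm}_\la(W)=\chi_{10}(\xi)\,\pr_gp(\G,\xi)\cdot\big(\pm i|\eta|_g^{-1}\Pi(g,\eta)W\big).$$
Since $\pr_gp\cdot h=-nh(\xi,\xi)/(2\ell)$, with indices raised by $g$, the symbol $(\la/\mu)v^{0,\pm}_\la$ is null.

Choose a dyadic partition of unity $\sum_{\theta_\la\leq\theta\leq1}\psi_\theta(\eta,\xi)=1$, where $\psi_\theta$ is supported in $\angle(\eta,\xi)\sim\theta$ if $\theta>\theta_\la$, and in $\angle(\eta,\xi)\les\theta$ if $\theta=\theta_\la$. Given matrix valued null symbols $v_\la^{1,\pm}$, let
\begin{gather*}
V^0_{\la,\theta}=\re\sum_\pm\Op_{\la\theta}\big(\psi_\theta(\pm\eta,\xi)v^{0,\pm}_\la\big)[W^\pm_\la],\qquad
V^1_{\la,\theta}=\sum_\pm\Op_{\la\theta}\big(\psi_\theta(\pm\eta,\xi)v^{1,\pm}_\la\big)[W^\pm_\la],\\
\PP_\ka=\re\,(\chi_{12}P_{\leq\ka}p)(x,D),\qquad\PP=\PP_{\mu_*},\qquad H=\PP+\sum_{\la,\theta}V^1_{\la,\theta}.
\end{gather*}
Pairs $(\la,\theta)$ indexing these operators always satisfy $2\leq\la\leq\mu_*$ and $\theta_\la\leq\theta\leq1$.

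\begin{proposition}\label{prop:red}
There are null symbols $v_\la^{1,\pm}$, supported in $\xi\in\mathrm{supp}\,\chi_{10}$, and a tensor $U$ such that
\begin{gather}
\nm U_2\les c_\mu,\qquad\nm{\chi_9(\pr_t-iH)U}_2+\mu^{-1}\nm{(\pr_t-iH)U}_2\les B^2c_\mu,\label{red1}\\
\nm{w_\mu}_2\les\nm{\chi_2U}_2+\ep c_\mu,\qquad\nm{w_\mu}_M\les\nm{\chi_2U}_M+\mu^{1/2}Bc_\mu .\label{red2}
\end{gather}
\end{proposition}

\subsubsection{Step 2: renormalization}

An operator of norm $O(\mu^{-10})$ is called \emph{negligible}. For a scalar or $\ell^2$-valued function $z(\xi)$, let $|z|_{\rm Lip}=\sup(|z|+\mu|\nabla z|)$.

\begin{proposition}\label{prop:ren}
There are uniformly bounded operators $\Psi(t)$ with uniformly bounded inverses, and scalar unitary operators $\Psi^0(t)$, with the following properties. Let each of $(\Psi',H')$, $(\Psi'',H'')$ be either $(\Psi,H)$ or $(\Psi^0,\PP)$, and let $Y=\Psi'z(D)(\Psi'')^{-1}$.
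\begin{enumerate}
\item[(i)] $\nm{Y-z(D)}\les\ep|z|_{\rm Lip}$ and $\nm Y+\mu\nm{[x,Y]}\les|z|_{\rm Lip}$.
\item[(ii)] The operators $\chi_j(\Psi')^{\pm1}(1-\chi_{j+1})$ and $(1-\chi_{j+1})(\Psi')^{\pm1}\chi_j$ are negligible.
\item[(iii)] If $z$ is supported in $\An_8$, then $\nm{\pr_tY-iH'Y+iYH''}\les B^2|z|_{\rm Lip}$.
\end{enumerate}
\end{proposition}

\subsubsection{Step 3: the Strichartz estimate}

\begin{proposition}\label{prop:str}
The unitary propagator $\Sc(t,t')$ of $\pr_t-i\PP$ satisfies
$$\nm{\chi_4\Sc(t,0)f}_{L^2([0,T];M)}\les\mu^{\frac23+3\delta}\nm f_2 .$$
\end{proposition}

\subsubsection{Proof of Theorem \ref{th:ap}}

Let $\widetilde U=\Psi^0\chi_3\Psi^{-1}U$. By \eqref{red1} and parts (ii), (iii) of Proposition \ref{prop:ren},
\begin{equation}\label{scalar}
\nm{(\pr_t-i\PP)\widetilde U}_2\les B^2c_\mu .
\end{equation}
Since $\PP$ is self-adjoint, part (i) and \eqref{red2} give
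$$\nm{w_\mu(t)}_2\les c_\mu(0)+\ep c_\mu(t)+\int_0^tB^2c_\mu\,dt' .$$
At bounded frequencies, \eqref{eqg} and \eqref{eqk} give $\nm{\pr_t(\pr g,k)_\la}_2\les E_r$. We square sum with the weights $\mu^r$, use Lemma \ref{lem:prod}(c), and absorb $\ep E_r(t)$. This yields $E_r(t)\les E_r(0)+\int_0^tB^2E_r$. By \eqref{boot} and Gronwall's lemma, $E_r(t)\les\nm{(\pr g,k)(0)}_{H^r}$. This improves the first bootstrap assumption.

Now take $r=\sigma$, so that $c_\mu\les\ep\mu^{-\sigma}$. Let $Y=\Psi(\Psi^0)^{-1}$. By (ii), $\chi_2U=\chi_2Y\chi_4\widetilde U$ up to a negligible term. By (i), the part of $Y$ which maps the shell $|x-x_0|\sim2^jR$, $j\geq2$, into the ball $|x-x_0|<R$ has norm $\les(\mu2^jR)^{-1}$; see \eqref{lip0} below. For $R\geq\mu^{-1}$, sum over the shells with $2^jR\leq1$ and treat the remaining region in one piece. We obtain
$$\nm{\chi_2Yf}_M\les\log\mu\,\nm f_M+\nm f_2 .$$
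Thus \eqref{scalar}, Duhamel's formula and Proposition \ref{prop:str} give
$$\mu^\gamma\nm{\chi_2U}_{L^2_tM}\les\ep\,\mu^{\frac{11}{15}+3\delta-\sigma}\log\mu,$$
which is summable in $\mu$. The last term in \eqref{red2} contributes $\ep\mu^{\al-\sigma}B\leq\ep B$, and bounded frequencies contribute $O(\ep)$. Hence $\nm{B-1}_{L^2_t}\les\ep$. This improves the second bootstrap assumption and proves the theorem.\qed

\medskip
Sections \ref{sec:red}, \ref{sec:ren} and \ref{sec:str} contain the proofs of the three propositions.

\section{Proof of Proposition \ref{prop:red} (reduction to a half-wave equation)}\label{sec:red}

In this section a term is \emph{acceptable} if its $L^2$ norm is $\les B^2c_\mu$.

\subsection{The null structure}

\begin{lemma}\label{lem:hel}
Let $\eta,\xi,\eta+\xi$ be nonzero. Any complete $g$-contraction of
$$\Pi(g,\eta)h_1\otimes\Pi(g,\xi)h_2\otimes\Pi(g,\eta+\xi)h_3$$
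with copies of $\eta$ and $\xi$ vanishes to second order where $\eta$ and $\xi$ are collinear.
\end{lemma}

\begin{proof}
Fix $\xi$ and the component of $\eta$ along $\xi$, and expand in the orthogonal component $\eta_\perp$. For small $\eta_\perp$, each of the three projections maps the range of $\Pi(g,\xi)$ isomorphically onto its own range. We may therefore take the $h_j$ in the range of $\Pi(g,\xi)$. The contraction is invariant under $g$-rotations about $\xi$. The rotation by $\pi/2$ changes the sign of each $h_j$, so the term of order zero vanishes. The rotation by $\pi$ fixes the $h_j$ and changes the sign of $\eta_\perp$, so the term of order one vanishes.
\end{proof}

\subsection{The equation at frequency $\mu$}

Write $S=P_{\leq\mu_*}$, $m_S=(Sm)(x,D)$, $\chi=\chi_{11}$ and $\pr_0=\pr_t-(SX)\cdot\pr$. We define
$$W=\chi k-\tfrac i2\ell_S\chi g,\qquad u=\Pi_SW .$$
Lemma \ref{lem:W} holds with $\chi$ in place of $P_\la$. Hence $W=u+\OO_\mu$, and $\chi k$ and $\chi\pr g$ are recovered from $u$ and $\bar u$ up to $\OO_\mu$.

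We need two formulas for operators acting at frequency $\mu$. If $m,m'$ are homogeneous in $\xi$ of degrees $d,d'$, then
\begin{equation}\label{compo}
m_Sm'_S-(mm')_S=\sum_{2\leq\la\leq\mu_*}\Op_\la\big((m(\xi+\eta)-m(\xi))\pr_gm'(\xi)\big)[g_\la]+O(\mu^{d+d'-1}B^2).
\end{equation}
Indeed, let $m=aq$ and $m'=a'q'$. Then $(Sa)(Sa')-S(aa')=O(\mu^{-2\al}B^2)$, and what remains is $(Sa)\sum_\la[q(D),a'_\la]q'(D)$. For $\la\geq2$, replace $a'_\la$ by $(P_{\leq\la}\pr_ga')g_\la$, move the coefficient out of the commutator, and merge it with $Sa$. By Lemma \ref{lem:prod}, each step costs $\mu^{d+d'-1}\la^{1-2\al}B^2$, which is summable.

If $m$ depends only on $(g,\xi)$, then
\begin{equation}\label{dt}
[\pr_0,m_S]=\sum_{2\leq\la\leq\mu_*}\Op_\la(-2n\,\pr_gm)[k_\la]+O(\mu^dB^2).
\end{equation}
Indeed, commuting the transport operator with $S$ and with $q(D)$ costs $\nm{\pr X}_\infty\les B^2$. We then apply \eqref{eqg} and Lemma \ref{lem:prod}(b).

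A \emph{quadratic term} is an expression $\Op_{\min(\la_1,\mu_*)}(c)[w_{\la_1}]w_{\la_2}$, with arguments among $\pr g$ and $k$ and output frequency $\sim\mu$, where
$$\text{either}\quad2\leq\la_1\leq\mu_*,\ \la_2\sim\mu,\qquad\text{or}\quad\mu_*<\la_1\sim\la_2 .$$
We require $c/n$ to be a sum of $g$-contractions of the arguments with the normalized frequencies $\eta/\la_1$, $\xi/\la_2$, $(\eta+\xi)/\mu$, with scalar coefficients which are uniformly smooth in these variables and in $g$. We claim that, at frequencies in $\An_{10}$ and up to acceptable terms,
\begin{equation}\label{eqW}
(\pr_t-ip_S)W=\sum(\text{quadratic terms})-\pr_i\pr_j\chi n-\tfrac i2\ell_S\big((Sg_{lj})\pr_i\chi X^l+(Sg_{il})\pr_j\chi X^l\big).
\end{equation}
To see this, apply $\chi$ to \eqref{eqk} and $-\frac i2\ell_S\chi$ to \eqref{eqg}. The following terms appear.

\begin{itemize}
\item Terms with an undifferentiated factor $n$ or $X$ of frequency $\la>\mu_*$, commutators of $\chi$ or $\ell_S$ with $Sn$ and $SX$, the products $w\,\pr(n,X)$, and $\mu(\chi(g\,\pr X)-(Sg)\pr\chi X)$. These are acceptable, because $\nm{\pr(n,X)}_\infty\les B^2$, $\nm{\pr(n,X)_\la}_2\les\la^{-\al}Bc_\la$ and $\nm{P_{\leq\la}w}_\infty\les\la^{1-\al}B$.

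\item The term $\chi(nQ)=\chi(fww)$. Replacing $f$ by $Sf$ costs $\mu^{-1}c_\mu(\mu^{1-\al}B)^2$ when both factors $w$ have frequency $\les\mu$. Otherwise it costs $\mu^{1/2-\al}B^2c_\mu$, by \eqref{mor}. Truncating the coefficient further at $\la_1\leq\mu_*$ costs $\la_1^{1-2\al}B^2c_\mu$, and commuting it with $\chi$ costs a relative factor $\mu^{-\al}B$. We are left with quadratic terms.

\item The term $\chi\big((1-S)(ng^{ab})\,\pr_a\pr_bg\big)$. By Lemma \ref{lem:prod}(c) and the same truncations, it gives quadratic terms, with error $\sum_{\la>\mu_*}\la^{1-2\al}B^2c_\la$. The commutator $[\chi,S(ng^{ab})]\pr_a\pr_bg$ has no spectrum in $\An_{10}$.

\item The principal terms. They combine into
$$\tfrac12\big((n\ell^2)_S-(n\ell)_S\ell_S\big)\chi g-\tfrac i2[\pr_0,\ell_S]\chi g+i\big(\ell_Sn_S-(n\ell)_S\big)\chi k,$$
which gives quadratic terms by \eqref{compo} and \eqref{dt}.
\end{itemize}

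This proves \eqref{eqW}. We now apply $\Pi_S$. The last two terms of \eqref{eqW} have norm $\les\mu^{1-\al}Bc_\mu$ and are annihilated by the symbol $\Pi$. Their images gain a factor $\mu^{-\al}B$ and are acceptable. In the quadratic terms we substitute Lemma \ref{lem:W}, using $u,\bar u$ for the second argument when $\la_1\leq\mu_*$. We then merge the coefficients, at the same costs as above. All three slots now carry a projection $\Pi$, so Lemma \ref{lem:hel} applies.

Two contributions remain. For signs $\iota_1,\iota_2$, let
$$\Omega=p(\eta+\xi)-p^{\iota_1}(\eta)-p^{\iota_2}(\xi)=n\big(|\eta+\xi|_g-\iota_1|\eta|_g-\iota_2|\xi|_g\big).$$
By \eqref{compo} and \eqref{dt}, the term $[\pr_t-ip_S,\Pi_S]W$ is, up to an acceptable error, a sum of bilinear expressions in $(W^{\iota_1}_\la,u)$ with symbols
$$-i\Omega\,\pr_g\Pi(\xi)\cdot h+i\big(\Pi(\xi+\eta)-\Pi(\xi)\big)\,\pr_gp(\xi)\cdot h,\qquad h=i\iota_1|\eta|_g^{-1}\Pi(\eta)W^{\iota_1}_\la,\quad\iota_2=+.$$
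In the same way, $(\PP-p_S)u$ has the symbols $\frac12(\pr_gp(\xi+\eta)-\pr_gp(\xi))\cdot h$. All of these are null.

We define $iv_\la^{1,\pm}$ as $\chi_{10}(\xi)$ times the total symbol of the terms in $(W^\pm_\la,u)$. Up to acceptable terms, we have obtained
\begin{equation}\label{equ}
\chi_9(\pr_t-iH)u=\chi_9(\mathcal Q_1+\mathcal Q_2).
\end{equation}
Here $\mathcal Q_1$ collects the terms in $(W^\pm_\la,\bar u)$ with $\la\leq\mu_*$, and $\mathcal Q_2$ the terms in $(W_{\la_1}^{\iota_1},W_{\la_2}^{\iota_2})$ with $\mu_*<\la_1\sim\la_2$. We include the factor $\chi_{10}(\eta+\xi)$ in their symbols.

\subsection{Removal of $\mathcal Q_1$ and $\mathcal Q_2$}

To a term with symbol $c$ and arguments $f_1,f_2$, we associate $\NN=\Op_\ka(ic/\Omega)[f_1]f_2$. For a constant metric and exact half-waves, $(\pr_t-ip)\NN$ equals the given term. The symbol $c/\Omega$ does not depend on $(n,X)$, so Lemma \ref{lem:prod}(a) controls its time derivative. Let $\la_2\gtrsim\mu$ be the frequency of $f_2$. For our metric there are two kinds of errors.

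First, there are the errors in the equations of $f_1$ and $f_2$. Second, we must truncate all coefficients at $\ka$, differentiate them, and commute them with the multipliers. If the multipliers are adapted to boxes with sides $\gtrsim\ka$, then by \eqref{comm} this costs $\la_2\ka^{-\al}B$ times our bound for $\NN$. This includes the replacement of $H$ by $\PP_\ka$, as $\nm{H-\PP_\ka}\les\mu\ka^{-\al}B$.

For $\mathcal Q_1$ we have $\Omega\sim\mu$, and we take $\ka=\la$. Then
$$\nm\NN_2\les\mu^{-1}\min(\la^{1-\al}B,\ep\la^{3/2-\sigma})c_\mu .$$
We use Lemma \ref{lem:W} in $L^\infty$ for $f_1$, and the bound $\nm{(\pr_t-ip_S)u}_2\les\mu^{1-\al}Bc_\mu$ for $f_2$. All errors are $\les\la^{1-2\al}B^2c_\mu$, and their sum is acceptable.

For $\mathcal Q_2$, write $\la=\la_2$ and $\zeta=\eta+\xi$, and decompose dyadically in $\theta=\angle(\zeta,\iota_1\eta)$. By Lemma \ref{lem:hel}, $c/\theta^2$ is a sum of functions adapted to pairs of sectors of aperture $\theta$ in $(\zeta,\eta)$. After separation of variables, such a symbol gives $\sum_\om m_\om(D)\big(m'_\om(D)f_1\cdot f_2\big)$. Both arguments may be localized to sectors. Orthogonality and \eqref{mor} therefore bound its $L^2$ norm by
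$$\mu^{1/2}\min\big(\nm{f_1}_2\nm{f_2}_M,\ \nm{f_1}_M\nm{f_2}_2\big).$$
Let $\theta_0=\mu^{-\beta}(\la/\mu)^{3/8}$. The part $\theta\les\theta_0$, which is the whole term if $\theta_0\geq1$, is bounded by
$$\theta_0^2\mu^{1/2}\la^{-\gamma}Bc_\la\les\mu^{-1/90}(\mu/\la)^{1/20}Bc_\mu .$$
For $\theta>\theta_0$ we use the identity
$$\Omega\cdot\big(|\zeta|_g-\iota_1|\eta|_g+\iota_2|\xi|_g\big)=2n\big(\langle\zeta,\eta\rangle_g-\iota_1|\zeta|_g|\eta|_g\big).$$
The right side has size $\mu\la\theta^2$, and the second factor on the left is smooth and $O(\la)$. Hence $\mu c/\Omega$ is again a sum of adapted functions. We take $\ka=\mu_*\theta$ and obtain
$$\nm\NN_2\les\mu^{-1/2}\min(\la^{-\gamma}B,\ep\la^{1-\sigma})c_\la .$$
Using Lemma \ref{lem:W} in $L^2$, we find that all errors are
$$\les\la(\mu\theta)^{-\al}\mu^{-1/2}\la^{-\gamma}B^2c_\la\les\mu^{1-2\al}\theta^{-\al}(\la/\mu)^{1/5}B^2c_\mu .$$
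Their sum over $\theta>\theta_0$ is $\les\mu^{-1/135}(\mu/\la)^{1/80}B^2c_\mu$, which is summable in $\la$.

Let $U$ be $u$ minus the sum of all the terms $\NN$. Then \eqref{red1} holds, and
$$\nm{U-u}_2\les\min(\mu^{-\al}B\log\mu,\ep)\,c_\mu.$$
Together with the recovery of $(\pr g,k)$ from $u$, Lemma \ref{lem:prod}(c) and \eqref{cyl}, this gives \eqref{red2}.\qed

\section{Proof of Proposition \ref{prop:ren} (renormalization)}\label{sec:ren}

\subsection{Sector operators}

Let $\la\leq\mu_*$, and let $\om$ range over a $\theta$-net of $\mathbb S^2$. Consider $\sum_\om f_\om(x)m_\om(D)$, where $m_\om$ is scalar and adapted to the sector $\{|\xi|\sim\mu,\ \angle(\xi,\om)\les\theta\}$, where $f_\om$ has spectrum in $\{|\eta|\les\la,\ |\eta\wedge\om|\les\la\theta\}$, and where $\nm{f_\om}_\infty\leq a$. We call this a \emph{sector operator of type $(\la,\theta)$ and size $a$}. We use the same name for sums of such operators, adding the sizes. Define
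$$\nm Y_\ka=\nm Y+\ka^{-1}\nm{[D,Y]}+\mu\nm{[x,Y]},$$
where $Y$ may be matrix valued or $\ell^2$-valued. For scalar $F$, let $[F]_\ka$ be the best constant in $\nm{[F,Y]}\leq[F]_\ka\nm Y_\ka$.

\begin{lemma}\label{lem:sec}
If $f$ is a scalar or $\ell^2$-valued function with $|\pr^jf|\les\rho^j$ for all $j\geq 0$, then
\begin{equation}\label{lip0}
\nm{[f,Y]}\les\rho\nm{[x,Y]} .
\end{equation}
Let $F,F'$ be sector operators of types $(\la,\theta)$, $(\la',\theta')$ and sizes $a,a'$.
\begin{enumerate}
\item[(a)] $\nm F\les a$. The operators $F^*$, $[x,F]$, $[D,F]$ have type $(\la,\theta)$ and sizes $\les a$, $a/(\mu\theta)$, $a\la$.
\item[(b)] If $F$ is scalar, then $[F]_\ka\les a(\la+\ka/\theta)/\mu$.
\item[(c)] If $F$ or $F'$ is scalar, then $[F,F']$ is a sum of products of two sector operators of these types. The sum of the products of the sizes is $\les aa'\mu^{-1}(\la/\theta'+\la'/\theta)$.
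\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:B}. Products will be estimated with (b) and the Leibniz rule.

For $\theta>\theta_\la$, define $A^j_{\la,\theta}$ like $V^j_{\la,\theta}$, with the symbol multiplied by $i/\Omega$, where $(\iota_1,\iota_2)=(\pm,+)$. For $\theta=\theta_\la$, set $A^j_{\la,\theta}=0$. The function $\Omega/\la$ is null, and its modulus is comparable to $\angle(\pm\eta,\xi)^2$. Thus the null symbols divided by $\theta^2$, and $\la\theta^2/\Omega$, are smooth on the scale of pairs of sectors. By Bernstein's inequality, the part of $W_\la^\pm$ in one sector is bounded in $L^\infty$ by $\la h$, where
$$h=h_{\la,\theta}=\min(\la^{-\al}B,\ \ep\theta\la^{-7/30}).$$
Separating variables, we see that the following operators have type $(\la,\theta)$ and the indicated sizes:
\begin{equation}\label{sizes}
V^0_{\la,\theta}:\ \mu\theta^2h,\qquad V^1_{\la,\theta}:\ \la\theta^2h,\qquad A^0_{\la,\theta}:\ \mu h/\la,\qquad A^1_{\la,\theta}:\ h .
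\end{equation}

\subsection{The integration by parts in time}

\begin{lemma}\label{lem:coh}
Let $\theta>\theta_\la$, $\ka=\la\theta$ and $\ka'\in\{\ka,\ka/2\}$. Then $\mathcal E^j=\pr_tA^j_{\la,\theta}-i[\PP_{\ka'},A^j_{\la,\theta}]-V^j_{\la,\theta}$ satisfies
$$[\mathcal E^0]_\ka+\nm{\mathcal E^1}\les\la^{1-\al}\ka^{-\al}B^2 .$$
\end{lemma}

\begin{proof}
Since $\PP_{\ka'}$ is self-adjoint, we may omit $\re$ in $A^0$ and $V^0$. Write $A^j$ as a sum of terms $eF[W]$, where $e$ is $P_{\leq\ka}$ of a function of $g$, $W=W_\la^\pm$, and $F[W]=\sum_\om(m_\om(D)W)m'_\om(D)$. Its size is at most $b=(\mu/\la)^{1-j}\la^{-\al}B$. We call \emph{error} a sum of products of operators of types $(\la,\theta)$ and $(\ka,1)$ with total size $\les\la\ka^{-\al}Bb$. By Lemma \ref{lem:sec}, errors satisfy the required bounds.

The term $(\pr_te)F[W]$ is an error. Next, by Lemmas \ref{lem:prod} and \ref{lem:W},
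$$\nm{\pr_tW-i(P_{\leq\ka}p^\pm)(x,D)W}_\infty\les\la\ka^{-\al}B\cdot\la^{1-\al}B .$$
By \eqref{comm}, moving the coefficients of $P_{\leq\ka}p^\pm$ through $m_\om(D)$ costs the same amount. So does merging them with $e$. Hence, up to an error, $\pr_t$ multiplies the symbol of $A^j$ by $ip^\pm(\eta)$.

The operator $\PP_{\ka'}$ is a sum of terms $aq+\frac12[q,a]$, where $q=q(D)$ has size $\mu$ and $\nm{\pr a}_\infty\les\ka^{1-\al}B$. The commutator $[q,a]$ has type $(\ka,1)$ and size $\ka^{1-\al}B$, so it produces errors. For the main part,
$$[aq,eF]=ae[q,F]+a[q,e]F-e[F,a]q .$$
By \eqref{comm}, the last two terms have sizes $\ka^{1-\al}Bb$ and $\theta^{-1}\ka^{1-\al}Bb=\la\ka^{-\al}Bb$. In the first term, the symbol is multiplied by $q(\xi+\eta)-q(\xi)=O(\la)$, so merging $a$ with $e$ produces an error. Altogether the symbol of $A^j$ has been multiplied by $-i\Omega$, which gives $V^j$.
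\end{proof}

\subsection{Ordering by transverse frequency}

For $1\leq\ka\leq\mu_*$, define
$$H_\ka=\PP_\ka+\sum_{\la\theta\leq\ka<\la}V^0_{\la,\theta}+\sum_{\la\theta\leq\ka}V^1_{\la,\theta},\qquad A_\ka=\sum_{\la\theta=\ka}(A^0_{\la,\theta}+A^1_{\la,\theta}).$$
Then $H_1=\PP_1$ and $H_{\mu_*}=H$. For $\ka\geq2$,
\begin{equation}\label{incr}
H_\ka-H_{\ka/2}=\sum_{\la\theta=\ka}(V^0_{\la,\theta}+V^1_{\la,\theta})+R_\ka,\qquad R_\ka=\PP_\ka-\PP_{\ka/2}-\sum_\theta V^0_{\ka,\theta}.
\end{equation}
For $0\leq\tau\leq1$, let $H_{\ka,\tau}=(1-\tau)H_{\ka/2}+\tau H_\ka$ and
$$\mathcal E_{\ka,\tau}=\pr_tA_\ka-i[H_{\ka,\tau},A_\ka]-(H_\ka-H_{\ka/2}).$$

\begin{lemma}\label{lem:err}
We have $\mathcal E_{\ka,\tau}=\mathcal E^0_{\ka,\tau}+\mathcal E^1_{\ka,\tau}+\mathcal E_\ka^{\rm out}$, where $\mathcal E^0_{\ka,\tau}$ is scalar and does not depend on the symbols $v^{1,\pm}_\la$, where $\chi_9\mathcal E_\ka^{\rm out}=\mathcal E_\ka^{\rm out}\chi_9=0$ and $\nm{\mathcal E_\ka^{\rm out}}\les\mu$, and where
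$$\sum_\ka\sup_\tau\big([\mathcal E^0_{\ka,\tau}]_\ka+\nm{\mathcal E^1_{\ka,\tau}}\big)\les B^2 .$$
\end{lemma}

\begin{proof}
The terms of Lemma \ref{lem:coh} are summable by \eqref{num}. The pieces with $\theta=\theta_\la$ in \eqref{incr} contribute $\la^{1-\al}\theta_\la^2B$, which is also summable.

Consider $R_\ka$. The part of $\PP_\ka-\PP_{\ka/2}$ carrying the cutoff $\chi_{12}-\chi_{10}$ gives $\mathcal E^{\rm out}_\ka$. By Lemmas \ref{lem:prod}(c) and \ref{lem:W}, the rest equals $\re\sum_\pm\Op_\ka(v_\ka^{0,\pm})[W_\ka^\pm]$, up to an operator of type $(\ka,1)$ and size $\mu\ka^{-2\al}B^2$. Decompose in angle and change $\Op_\ka$ into $\Op_{\ka\theta}$. The difference is a sum of products of a function of frequency $\les\ka$ and size $(\ka\theta)^{-\al}B$ with an operator of type $(\ka,\theta)$ and size $\mu\theta^2\ka^{-\al}B$. Thus $R_\ka$ contributes $\sum_\theta\theta^{1-\al}\ka^{1-2\al}B^2$.

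It remains to commute $A^j=A^j_{\la,\theta}$, where $\la\theta=\ka$, with $V^{j'}=V^{j'}_{\la',\theta'}$, where $\la'\theta'\leq\ka$. If $j'=0$ we also have $\la'\geq\ka$. Let $h'=h_{\la',\theta'}$. By \eqref{sizes} and Lemma \ref{lem:sec}(c), $[A^0,V^0]$ has total size $\les\mu\theta'hh'$. Therefore
$$\big[[A^0,V^0]\big]_\ka\les\theta'hh'(\la+\la'+\ka/\theta')\les\la hh' .$$
In the same way,
$$\nm{[A^1,V^0]}\les\la\theta'hh',\qquad\nm{[A^0,V^1]}+\nm{[A^1,V^1]}\les\la'\theta'hh' .$$
The sum over $(\la',\theta')$ is $\les\la^{1-\al}\ka^{-\al}B^2\log\la$, which is summable by \eqref{num}.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:ren}}

Let $\Psi=e^{iA_{\mu_*}}\cdots e^{iA_4}e^{iA_2}$, and let $\Psi^0$ be the same product for $v^{1,\pm}_\la=0$. The $A^0_{\la,\theta}$ are self-adjoint, and $\sum\nm{A^1_{\la,\theta}}\les\ep$. So all partial products and their inverses are bounded. Define
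$$Y_1=z(D),\qquad Y_{\ka,\tau}=e^{i\tau A_\ka'}Y_{\ka/2}e^{-i\tau A''_\ka},\qquad Y_\ka=Y_{\ka,1}.$$

\emph{Proof of (i).} Commute the equation $\pr_\tau Y=i(A'_\ka Y-YA''_\ka)$ with $x$ and $D$. The commutators solve the same equation with source terms. For $\la\theta=\ka$, Lemma \ref{lem:sec} gives
$$\mu\big[[x,A^0]\big]_\ka+\ka^{-1}\big[[D,A^0]\big]_\ka+\nm{A^1}_\ka\les h/\theta,\qquad[A^0]_\ka\les h .$$
Now $\sum h_{\la,\theta}/\theta\les\ep$, and $\nm\cdot_\ka$ decreases with $\ka$. Gronwall's lemma gives
\begin{equation}\label{Ylip}
\nm{Y_{\ka,\tau}}_\ka\les|z|_{\rm Lip},\qquad\nm{Y-Y_\ka}\les\sum_{\la\theta>\ka}h_{\la,\theta}\,|z|_{\rm Lip}\les\min(\ep,\ka^{-\al}B)|z|_{\rm Lip}.
\end{equation}

\emph{Proof of (ii).} We use exponential weights. Let $|\zeta|=C_1\mu^{-1}\log\mu$, with $C_1$ a large absolute constant. By Taylor's formula and Bernstein's inequality,
$$\nm{e^{\zeta\cdot D}A^j_{\la,\theta}e^{-\zeta\cdot D}-A^j_{\la,\theta}}\les\frac{\mu h}\la\big(e^{C\la|\zeta|}-1\big)\les h\,\mu^{CC_1\la/\mu}\log\mu .$$
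If $c_0$ is small, then $\mu^{CC_1\la/\mu}\les\la^{1/10}$ for $\la\leq\mu_*$, and the sum over $(\la,\theta)$ is $O(\ep\log\mu)$. Hence every partial product, conjugated by $e^{\zeta\cdot D}$, has norm $\les\mu$. The same holds for its inverse. These operators are therefore negligible between a ball of radius $c\mu$ and a half-space at distance $c\mu$ from it. Finitely many such pairs give (ii), for all partial products.

\emph{Proof of (iii).} Let $\DD_{\ka,\tau}Y=\pr_tY-iH'_{\ka,\tau}Y+iYH''_{\ka,\tau}$. Differentiation gives
$$\pr_\tau\Big(e^{-i\tau A'_\ka}(\DD_{\ka,\tau}Y_{\ka,\tau})e^{i\tau A''_\ka}\Big)=ie^{-i\tau A'_\ka}\big(\mathcal E'_{\ka,\tau}Y_{\ka,\tau}-Y_{\ka,\tau}\mathcal E''_{\ka,\tau}\big)e^{i\tau A''_\ka}.$$
The two errors have the same scalar part $\mathcal E^0$, which therefore enters only through a commutator. By (ii), the contribution of $\mathcal E^{\rm out}$ is $O(\mu^{-9}|z|_{\rm Lip})$. At the first stage, $\nm{[\PP_1,z(D)]}\les|z|_{\rm Lip}$. We integrate in $\tau$ and sum in $\ka$, using \eqref{Ylip} and Lemma \ref{lem:err}. This gives (iii).\qed

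\section{Proof of Proposition \ref{prop:str} (the Strichartz estimate)}\label{sec:str}

In this section, $\DD Y=\pr_tY-i[\PP,Y]$ and
$$\vt=\mu^{-1/3},\qquad K=\mu^\delta,\qquad\ka_0\sim\mu^{10/17},\qquad\Lambda(t)=K^{-3}\vt^{-1}B(t).$$
Note that $\ka_0^{-\al}\sim\vt$ and $\ka_0^{1-\al}B\leq\Lambda$.

\subsection{The renormalized directions}

Let $\vt\leq\theta\leq1$. Choose homogeneous cutoffs $\chi_\om$ to caps of radius $\sim\min(K\theta,1)$, with $\sum\chi_\om^2=1$. Set $Y_\om=\Psi^0\chi_5\chi_\om(D)(\Psi^0)^{-1}$. These operators are self-adjoint. Applying Proposition \ref{prop:ren} to the column $(Y_\om)_\om$, we get
\begin{equation}\label{DY}
\nm{\DD(Y_\om)_\om}\les\big(1+(K\theta)^{-1}\big)B^2 .
\end{equation}
The next lemma identifies the physical direction of a wave in the range of $Y_\om$. It is proved in Appendix \ref{app:C}.

\begin{lemma}\label{lem:dir}
There are maps $N(t,x,\cdot):\mathbb S^2\to\mathbb S^2$, $O(\ep)$-close to the identity in $C^1$, with $|\pr_xN|\les\Lambda$, such that the following holds at each time. If $b(\xi)$ is smooth and homogeneous of degree zero, and $f$ is supported in $|x-x_0|\les K^2\vt^2$, then
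$$\Big(\sum_\om\nm{Y_\om\big(b(D)-b(N(x_0,\om))\big)f}_2^2\Big)^{1/2}\les(K\theta+\vt B)\nm f_2 .$$
\end{lemma}

\subsection{Reduction to an almost orthogonality estimate}

By \eqref{boot}, we can split $[0,T]$ into $O(\vt^{-1})$ intervals $J$ with $|J|\leq\int_JB^2\leq\vt$. Let $Q$ be the best constant in $\nm{\chi_4\Sc(t,0)f}_{L^2(J;M)}\leq Q\nm f_2$. It suffices to prove that $Q^2\les K^6\mu$.

Choose measurably balls $\mathcal B_t$ with centers $x_t$ and radii $R_t$, and let $e(t)=R_t^{-1}\chi_4{\bf 1}_{\mathcal B_t}$. By \eqref{cyl}, $\nm{e(t)}\les\mu$. For $I\subset J$ and $\phi\in L^2(J\times\R^3)$, set
$$F_I=\int_I\Sc(t_0,t)e(t)\phi(t)\,dt,\qquad\nm\phi_I=\nm\phi_{L^2(I\times\R^3)} .$$
Inner products of the $F_I$ do not depend on $t_0$. By duality, $Q$ is the supremum of $\nm{F_J}_2/\nm\phi_J$ over all choices. Let $I,I'\subset J$ have length $\tau\geq\mu^{-1}$ and lie at distance between $\tau$ and $2\tau$ from each other. We will prove that
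\begin{equation}\label{orth}
|\langle F_I,F_{I'}\rangle|\les(K^{-1}Q^2+K^5\mu)\nm\phi_I\nm\phi_{I'} .
\end{equation}
For intervals of length $\sim\mu^{-1}$ we have trivially $\nm{F_I}_2^2\les\mu\nm\phi_I^2$. A Whitney decomposition of $J\times J$ then gives $Q^2\les(K^{-1}Q^2+K^5\mu)\log\mu$. For large $\mu$, this implies $Q^2\les K^6\mu$.

To prove \eqref{orth}, normalize $\nm\phi_I=\nm\phi_{I'}=1$. Let $\widetilde I$ be the convex hull of $I\cup I'$, and let $t_0$ be its left endpoint. We take
$$\theta=(\mu\tau)^{-1/2}\in[\vt,1],\qquad L=K^2\theta\tau=K^2(\tau/\mu)^{1/2}\in[K^2\mu^{-1},K^2\vt^2].$$
The times at which $R_t>L$ contribute at most $\tau^{1/2}/L=K^{-2}\mu^{1/2}$ to $\nm{F_I}_2$. So we may assume that $R_t\leq L$.

\subsection{A decomposition into tubes}

Let $b_\om(t,x)$ be the mollification in $x$, at scale $L$, of $-(\pr_\xi P_{\leq\ka_0}p)(x,N(t,x,\om))$. Then $|\pr_x^jb_\om|\les\Lambda L^{1-j}$ for $j\geq1$, and $\int_J\Lambda\leq K^{-3}$. Moreover,
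\begin{equation}\label{trans}
|b_\om-b_{\om'}+\om-\om'|\les\ep|\om-\om'| .
\end{equation}
Let $\sum_\nu\varphi_\nu^2=1$ be a smooth partition of $\R^3$ at scale $L$, and solve
$$(\pr_t+b_\om\cdot\pr)\varphi_{\om,\nu}=0,\qquad\varphi_{\om,\nu}(t_0)=\varphi_\nu .$$
On $\widetilde I$, the function $\varphi_{\om,\nu}$ stays smooth at scale $L$ and is supported within $O(L)$ of an integral curve of $b_\om$. Let $\YY$ be the column $(Y_\om\varphi_{\om,\nu})_{\om,\nu}$.

\begin{lemma}\label{lem:tube}
We have $\int_{\widetilde I}\nm{\DD\YY}dt\les K^{-1}$ and $\nm{Y_\om\varphi_{\om,\nu}e(t)}\les\mu(K\theta+\vt B)\log\mu$.
\end{lemma}

\begin{proof}
Let $(\rho_y)_{y\in L\mathbb Z^3}$ be a smooth partition of unity at scale $L$. Expand $\varphi_{\om,\nu}$ and $L\pr\varphi_{\om,\nu}$ in Fourier series on the support of each $\rho_y$. Their dependence on $\om$ is then carried by bounded, rapidly decaying scalar coefficients. For each $(\om,y)$, only $O(1)$ indices $\nu$ occur. We may therefore estimate columns as if these cutoffs did not depend on $\om$.

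Let ${\bf V}=-(\pr_\xi(\chi_{12}P_{\leq\mu_*}p))(x,D)$. Taylor's formula in the kernel of $\PP$ gives
$$\DD(Y_\om\varphi_{\om,\nu})=(\DD Y_\om)\varphi_{\om,\nu}+Y_\om({\bf V}-b_\om)\cdot\pr\varphi_{\om,\nu}+O\big((\mu L^2)^{-1}+\vt B/L\big),$$
where the error is measured as a column. Move the coefficients of ${\bf V}$ to the right, truncate them at $\ka_0$, and freeze them at $y$ on the support of $\rho_y$. This changes ${\bf V}$ by $O(\vt B+L\Lambda)$. Freezing $b_\om$ costs $O(L\Lambda)$. We can now apply Lemma \ref{lem:dir} with $b=-(\pr_\xi P_{\leq\ka_0}p)(y,\cdot)$. Together with \eqref{DY}, it yields
$$\nm{\DD\YY}\les B^2+\frac{B^2}{K\theta}+\frac{K\theta}L+\frac{\vt B}L+\Lambda+\frac1{\mu L^2}.$$
Since $\int_{\widetilde I}B\les(\tau\vt)^{1/2}$, the integrals of these six terms are $\les\vt$, $K^{-1}$, $K^{-1}$, $K^{-2}$, $K^{-3}$, $K^{-4}$.

For the second bound, let $\nm f_2=1$, $f'=\chi_4\varphi_{\om,\nu}Y_\om f$ and $\varrho=K\theta+\vt B$. Take the adjoint of Lemma \ref{lem:dir} with $b=\xi/|\xi|$, and commute $\varphi_{\om,\nu}$ with $\chi_6b(D)$ at the cost $(\mu L)^{-1}\leq\theta$. This gives $\nm{(D/|D|-N_0)f'}_2\les\varrho$ for a unit vector $N_0$. Split $f'$ according to the angle $\varrho'\geq\varrho$ between the frequency and $N_0$, including all smaller angles in the first piece. Each dyadic piece has $L^2$ norm $\les\varrho/\varrho'$ and spectrum in a cylinder of radius $\les\mu\varrho'$. By \eqref{cyl}, $\nm{f'}_M\les\mu\varrho\log\mu$, which is the adjoint of the claim.
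\end{proof}

\subsection{End of the proof of Proposition \ref{prop:str}}

The partial integrals in the definition of $F_I$ have norm at most $Q$. So for any family of operators $Z(t)$, Duhamel's formula gives
\begin{equation}\label{duh}
\Big\|Z(t_0)F_I-\int_I\Sc(t_0,t)Z(t)e(t)\phi(t)\,dt\Big\|_2\leq Q\int_{\widetilde I}\nm{\DD Z}\,dt .
\end{equation}
First take $Z=1-Y$, where $Y=\sum Y_\om^2=\Psi^0\chi_5^2(\Psi^0)^{-1}$. The operator $Z\chi_4$ is negligible and $\int_J\nm{\DD Z}\les\vt$. Thus $F_I=Y(t_0)F_I+O(\vt Q+\mu^{-9})$. Next, by \eqref{lip0} and Proposition \ref{prop:ren}(i),
$$\YY(t_0)^*\YY(t_0)=\sum_\nu\varphi_\nu Y(t_0)\varphi_\nu=Y(t_0)+O((\mu L)^{-1}).$$
We now apply \eqref{duh} with $Z=\YY$ to both $F_I$ and $F_{I'}$. Up to $O(K^{-1}Q^2+1)$, the left side of \eqref{orth} is at most
\begin{equation}\label{mainterm}
\int_I\int_{I'}\sum_{\om,\nu}\nm{Y_\om\varphi_{\om,\nu}e\phi(t)}_2\,\nm{Y_\om\varphi_{\om,\nu}e\phi(t')}_2\,dt'dt .
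\end{equation}
Since $\mu L\geq K^2$, the rapid decay of the kernel of $\chi_4$ lets us discard every tube which does not pass within $O(L)$ of both $(t,x_t)$ and $(t',x_{t'})$.

Suppose that two tubes, with labels $\om$ and $\om'$, pass near both points. Let $d$ be the difference of their central curves. Then $|d|\les L$ at the times $t$ and $t'$, and $|d|\les L+\tau|\om-\om'|$ on $\widetilde I$ by Gronwall's lemma. Integrating the equation for $d$ between $t$ and $t'$ and using \eqref{trans}, we find
$$\tau|\om-\om'|\les L+(\ep+K^{-3})\tau|\om-\om'| .$$
Hence $|\om-\om'|\les K^2\theta$, and only $O(K^2)$ tubes remain. By Lemma \ref{lem:tube} and Cauchy--Schwarz, \eqref{mainterm} is
$$\les K^2\mu^2(\log\mu)^2\int_{\widetilde I}(K\theta+\vt B)^2dt\les K^5\mu^2(\theta^2\tau+\vt^3)\les K^5\mu .$$
This proves \eqref{orth}, and with it Proposition \ref{prop:str}.\qed

\appendix

\section{Proof of Lemmas \ref{lem:prod} and \ref{lem:W}}\label{app:A}

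\begin{proof}[Proof of Lemma \ref{lem:prod}]
By \eqref{mor} and Sobolev's embedding, the $C^\al$ and $C^{7/30}$ seminorms of $\G$ are $\les B$ and $\les\ep$. The same then holds for $f$, which gives the $L^\infty$ bounds in (a). The Moser estimate, in its frequency envelope form, gives $\nm{f_\la}_2\les\la^{-1}c_\la$ for $\la\geq2$. The $L^2$ and $M$ bounds now follow from
$$P_\la(fw)=P_\la(fw_{\gtrsim\la})+P_\la(f_{\sim\la}w_{\ll\la}),$$
because $0<\gamma<7/30$. The bound on the time derivative follows from these bounds and \eqref{eqg}.

For (b), write
$$P_\la(fw)-fw_\la=[P_\la,f_{\ll\la}]w+P_\la(f_{\gtrsim\la}w)-f_{\gtrsim\la}w_\la .$$
For the $L^2$ bound we put $f$ in $L^\infty$, except in the product $f_{\sim\la}w_{\ll\la}$, where we put $f$ in $L^2$. For the $L^\infty$ bound, the high-high terms sum to $\sum_{\la'\gtrsim\la}\la'^{1-2\al}B^2$, which converges since $\al>1/2$.

By (a), it suffices to treat $P_\la(fww)$ with $f=1$. The low-high terms are bounded using $\nm{P_{\leq\la}w}_\infty\les\min(\la^{1-\al}B,\ep\la)$. By \eqref{mor}, the high-high terms at frequency $\la'\gtrsim\la$ are bounded by $\la\la'^{-2\gamma}B^2$ in $L^\infty$, and by $\la^{1/2}\min(\la'^{-\gamma}B,\ep\la'^{1-\sigma})c_{\la'}$ in $L^2$. Both sums converge and give (b).

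By \eqref{ell}, $\pr_a(g^{ab}\pr_b(n,X))$ has the form $fww$. So (b) gives $g^{ab}\pr_a\pr_b(n,X)_\la=\la\OO_\la$. As $g$ is close to $\delta$, we get $\pr(n,X)_\la=\OO_\la$. Summation gives the bound on $\nm{\pr(n,X)}_\infty$ and, with \eqref{ell2}, the bound on $E_r$. Finally, apply (b) to $\pr f=f'(\G)\pr\G$ and invert the gradient at frequency $\la$. This gives the formula for $P_\la f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:W}]
Consider operators of order zero acting at frequency $\la$. By Lemma \ref{lem:prod}(a), truncating their coefficients at $\la/100$, or composing them symbolically, costs $O(\min(\la^{-\al}B,\ep))$ on $L^2$ and on $L^\infty$. A time derivative of a truncated function of $g$ costs $\la$ times this amount. By Lemma \ref{lem:prod}, equations \eqref{eqg} and \eqref{eqk} give
$$(\pr_t-X\cdot\pr)g_\la=-2nk_\la+\OO_\la,\qquad(\pr_t-X\cdot\pr)k_\la=\tfrac12n\ell^2(g,D)g_\la+\la\OO_\la .$$
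The equation for $W^\pm_\la$ follows. Similarly, the expressions \eqref{cons2}, with $k_\la$ and $g_\la$ in place of the differentiated factors, are $\la\OO_\la$. The kernel of their symbol consists exactly of the pairs of transverse traceless tensors. Hence $(1-\Pi)(g,D)k_\la=\OO_\la$ and $(1-\Pi)(g,D)g_\la=\la^{-1}\OO_\la$. Solving for $k_\la$ and $g_\la$ in terms of $W^\pm_\la$ finishes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:sec}}\label{app:B}

We have $\nm{[e^{i\zeta\cdot x},Y]}\les|\zeta|\nm{[x,Y]}$. Let
$$\widetilde Y=\int e^{i\rho\zeta\cdot x}\,Y\,e^{-i\rho\zeta\cdot x}\phi(\zeta)\,d\zeta,$$
where $\phi$ is a Schwartz function with integral $1$ and compactly supported Fourier transform. Then $\nm{Y-\widetilde Y}\les\rho\nm{[x,Y]}$, and the kernel of $\widetilde Y$ is supported within $O(\rho^{-1})$ of the diagonal. It is therefore enough to estimate $[f,\widetilde Y]$ on one cube of side $O(\rho^{-1})$. Expanding $f$ in a Fourier series on a larger cube proves \eqref{lip0}. Conjugating by the Fourier transform, we also get $\nm{[m_\om(D),Y]}\les(\mu\theta)^{-1}\nm{[D,Y]}$.

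The operators $f_\om m_\om(D)$ have finitely overlapping input frequencies and finitely overlapping output frequencies. This gives $\nm F\les a$. For the adjoint, expand $\overline{m_\om}(\xi+\eta)$ in a Fourier series in $\eta$ on the box $\{|\eta|\les\la,\ |\eta\wedge\om|\les\la\theta\}$. The statements on $[x,F]$ and $[D,F]$ are immediate.

For (b), average $Y$ over translations, as above. At the cost $(\mu\theta)^{-1}\nm{[D,Y]}$, we may assume that $Y$ changes frequencies by $\ll\mu\theta$. The operators
$$[f_\om m_\om(D),Y]=f_\om[m_\om(D),Y]+[f_\om,Y]m_\om(D)$$
are then almost orthogonal, and each has norm $\les a\big((\mu\theta)^{-1}\nm{[D,Y]}+\la\nm{[x,Y]}\big)$.

Part (c) is trivial unless $\la\ll\mu\theta'$ and $\la'\ll\mu\theta$. In that case, insert the last expression of \eqref{comm} in
$$[fm,f'm']=f[m,f']m'-f'[m',f]m .$$
For each $l$, the sums over the two sector indices factor. This gives the required products.\qed

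\section{Proof of Lemma \ref{lem:dir}}\label{app:C}

We fix a time and compare the stages $\ka\leq\ka_0$ of $\Psi^0$ with classical flows. The pieces with $\la\theta\leq\ka_0$ satisfy $\la\leq\la_*=\ka_0^{9/7}\sim\mu^{90/119}$ and $\theta\geq\theta_*=\la_*^{-\beta}$. (Until the last paragraph, $\theta$ denotes the angle of such a piece.) We have
$$\la_*\ll\mu\theta_*,\qquad\ka_0/\theta_*=\la_*,\qquad\ka_0/\mu\leq\vt,\qquad\la_*^{1-\al}\log\mu\sim\mu^{39/119}\log\mu\leq K^{-3}\vt^{-1}.$$
Let $\Sigma$ be the class of symbols with $|\pr_x^j\pr_\xi^lz|\les\la_*^j(\mu\theta_*)^{-l}$. The Calder\'on--Vaillancourt theorem and the composition formula with remainder apply in $\Sigma$; see \cite[Sections 18.5--18.6]{Ho}.

\emph{The classical flows.} In the symbol of $A^0_{\la,\theta}$, replace $\Omega$ by its limit $n(\pr_\xi\ell\cdot\eta\mp|\eta|_g)$ as $\la/\mu\to0$. Remove the cutoff $\chi_{10}$ and take the real part. This defines a function $a_{\la,\theta}(x,\xi)$, homogeneous of degree one in $\xi$. By \eqref{comm},
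\begin{equation}\label{rem}
A^0_{\la,\theta}-(\chi_{10}a_{\la,\theta})(x,D)\quad\text{has type $(\la,\theta)$ and size $\les h/\theta$.}
\end{equation}
Use the coordinates $(\ka x,\xi/\mu)$, with $\ka=\la\theta$ and $|\xi|\sim\mu$. The derivatives of order $j$ of the Hamiltonian vector field of $a_{\la,\theta}$ are
$$\les h\theta^{-j}\les\ep\la^{-1/90}\theta_*^{-(j-2)_+}.$$
Given a symbol $z_1(\xi)$, solve $\pr_\tau z=\{\sum_{\la\theta=\ka}a_{\la,\theta},z\}$ for $0\leq\tau\leq1$, successively for $\ka=2,4,\dots,\ka_0$. Differentiating this transport equation and using Gronwall's lemma, we see that the bounds
\begin{equation}\label{class}
|\pr^jz|\les\theta_*^{-(j-2)_+}\quad(j\geq0)
\end{equation}
are propagated, in the coordinates of the current stage. In particular, $z\in\Sigma$, with two derivatives bounded at the better scales $\ka$ and $\mu^{-1}$. The same argument shows that $z$ and $\mu\pr_\xi z$ change in total by $O(\ep)$. In the original coordinates it gives
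\begin{equation}\label{xlip}
|\pr_xz|\les\mu^{-1}\sum_{\la\theta\leq\ka_0}\sup|\pr_x^2a_{\la,\theta}|\les\sum_{\la\theta\leq\ka_0}\la^{1-\al}B\les\Lambda .
\end{equation}
Let ${\bf d}(x,\xi)$ be the result of this procedure for $z_1=\xi/|\xi|$. It is homogeneous of degree zero, and ${\bf d}(x,\cdot)$ is a diffeomorphism of $\mathbb S^2$ which is $O(\ep)$-close to the identity in $C^1$. We define $N(x,\cdot)$ as its inverse. Then $N$ satisfies \eqref{class} in the angular variable, and $|\pr_xN|\les\Lambda$.

\emph{Comparison with $\Psi^0$.} Let $\widetilde b=b\circ N(x_0,\cdot)$ and $z_1=\chi_7(\xi)\widetilde b(\xi/|\xi|)$. Let $Y=\Psi^0z_1(D)(\Psi^0)^{-1}$. The flows change $|\xi|$ by a factor $1+O(\ep)$, so $z$ stays supported where $\chi_{10}=1$. We claim that
$$\nm{i[A^0_{\la,\theta},z(x,D)]-\{a_{\la,\theta},z\}(x,D)}\les\frac{h\la}{\theta\mu}\les\ep\la^{-1/90}\frac\ka\mu .$$
The contribution of \eqref{rem} is bounded by Lemma \ref{lem:sec}(b). The remainder in the composition formula involves $\pr_\xi^2a\,\pr_x^2z$ and $\pr_x^2a\,\pr_\xi^2z$, and both lie in $(h\la/\mu)\Sigma$ by \eqref{class}. This proves the claim. We sum over the stages, using unitarity, and apply \eqref{Ylip} at $\ka_0$. For the final symbol $z$, this gives
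$$\nm{Y-z(x,D)}\les\vt B,\qquad z(x_0,\xi)=\widetilde b({\bf d}(x_0,\xi))=b(\xi)\quad\text{on }\mathrm{supp}\,\chi_6 .$$

\emph{Freezing the position.} Let $\rho$ be a cutoff at scale $K^2\vt^2$, equal to $1$ on the support of $f$. Its commutators with $z(x,D)$ and $z(x_0,D)$ are $O(\vt)$. The symbol $\rho(x)(z(x,\xi)-z(x_0,\xi))$ belongs to $\Sigma$, and it is $O(K^{-1}\vt B)$ by \eqref{xlip}. By interpolation with derivatives of high order, any fixed number of its seminorms in $\Sigma$ are $O(\vt B)$. Hence
$$\nm{Yf-z(x_0,D)f}_2\les\vt B\nm f_2 .$$

Since $(Y_\om)_\om(1-\chi_6)$ is negligible, we may replace $b(D)f$ by $Yf$ in the statement of the lemma. The column $\big(Y_\om(Y-\widetilde b(\om))\big)_\om$ is unitarily equivalent to the multiplier $\big(\chi_5\chi_\om(\widetilde b(\xi/|\xi|)-\widetilde b(\om))\big)_\om$. Its norm is bounded by a multiple of the radius $K\theta$ of the caps.\qed

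\end{document}
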